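# An integral Mandell theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Antieau, Horel and Kubrak–Shuklin–Zakharov showed that integral cochains are fully faithful on nilpotent spaces of finite type, once they carry a binomial structure or a λ-structure with trivialized Adams operations. We show that a change of coefficients makes all such structure unnecessary. There is an integral domain $\mathcal O$ for which $X\mapsto C^*(X;\mathcal O)$ is fully faithful on these spaces as a functor to plain $E_\infty$-$\mathcal O$-algebras. We determine all rings with this property and obtain spherical and synthetic versions. Using local systems over the same ring, we extend the result to virtually nilpotent spaces.

## 1. Introduction

We work in ∞-categories, and tensor products and completions are derived. For an $E_\infty$-ring $A$ and a space $X$, let $A^X$ be the cochain algebra. Write $\mathrm{Map}_A$ for mapping spaces of $E_\infty$-$A$-algebras. A space has *finite type* if each of its integral homology groups is finitely generated.

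Say that $A$ **models** $X$ if
$$\mathrm{Map}(Y,X)\longrightarrow \mathrm{Map}_A(A^X,A^Y)$$
is an equivalence for every space $Y$. Both sides turn colimits in $Y$ into limits, so it suffices to check $Y=*$.

### Known results

Mandell proved that $\overline{\mathbb F}_p$ models connected $p$-complete nilpotent spaces of finite $p$-type [M1]. For $p$-completions of finite complexes, Yuan [Y] (simply connected case) and Burklund–Subramanian [BS, Cor. 0.5] (nilpotent case) extended this to suitable $p$-complete ring spectra. Bachmann–Burklund removed the finiteness hypothesis by using coalgebras [BB]. All of these results are $p$-adic.

Integrally, Mandell showed that $X\mapsto\mathbb Z^X$ is faithful but not full on nilpotent spaces of finite type. He also showed that coefficients in $\prod_pW(\overline{\mathbb F}_p)$ recover only the profinite completion [M2]. Toën proved analogous results for affine stacks [T]. The known fully faithful integral cochain models all add structure:

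* Yuan uses spherical cochains with trivializations of Frobenius, for simply connected finite complexes [Y].
* Antieau uses derived λ-rings with coherent trivializations of all Adams operations, for nilpotent spaces of finite type [A, Thm. 1.4].
* Horel [H] and Kubrak–Shuklin–Zakharov [KSZ] use cosimplicial and derived binomial rings, for the same spaces. Their models agree with Antieau's by [DPA, §7.4].

There are also integral chain models without finiteness hypotheses. They use coalgebras over the homology comonad [BH], or strict simplicial coalgebras [St]. Each of the models above inverts integral homology equivalences.

### New results

The introduction of [A] explains that $E_\infty$-rings have too many maps, and that one needs additional structure to cut them down. Our main theorem shows that a change of coefficients suffices.

**Theorem A.** *There is an integral domain $\mathcal O$ that models every nilpotent space of finite type. It satisfies $\mathcal O/p\cong\overline{\mathbb F}_p$ for all primes $p$, and $\mathcal O\otimes\mathbb Q$ is a polynomial ring over $\mathbb Q$.*

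Thus Antieau's functor remains fully faithful after one forgets the trivializations, the λ-operations and the derived ring structure, and then tensors with $\mathcal O$.

We also classify the possible coefficients. Call a spectrum $M$ **complete** if the mapping spectrum $\hom(\mathbb Q,M)$ vanishes, or equivalently if $M\simeq\prod_pM^\wedge_p$. For an abelian group this means $\mathrm{Hom}(\mathbb Q,M)=\mathrm{Ext}(\mathbb Q,M)=0$.

**Definition.** A commutative ring $R$ is a **Mandell ring** if:

* **(R1)** for every prime $p$, the sequence $0\to\mathbb F_p\to R/pR\xrightarrow{x\mapsto x-x^p}R/pR\to0$ is exact;
* **(R2)** the abelian group $R/\mathbb Z$ is complete.

Condition (R1) forces $\mathbb Z\to R$ to be injective.

**Theorem B.**

1. *For a commutative ring $R$, the following are equivalent: (a) $R$ is a Mandell ring; (b) $R$ models every nilpotent space of finite type; (c) $R$ models $S^1$.*
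2. *For a connective $E_\infty$-ring $A$, the following are equivalent: (a) $\pi_0A$ is a Mandell ring and $\pi_mA$ is complete for all $m\ge1$; (b) $A$ models every nilpotent finite complex; (c) $A$ models $S^1$.*

Let $\mathbb S_{\mathrm{syn}}$ be the integral synthetic sphere, that is, the sphere with its Adams–Novikov filtration.

**Theorem C.** *There is a flat $E_\infty$-ring $\mathbb S_{\mathcal O}$ with $\pi_0\mathbb S_{\mathcal O}=\mathcal O$ that models every nilpotent finite complex. In filtered $E_\infty$-rings, $\mathbb S_{\mathcal O}\otimes\mathbb S_{\mathrm{syn}}$ models every nilpotent space of finite type.*

The first statement is an integral spherical model without the Frobenius data of [Y]. The second gives the integral refinement of [A, Thm. 6.1] predicted in [A, Conj. 7.8]. It does not use the synthetic λ-rings proposed there.

Finally, we enlarge the class of spaces. Let $\mathcal P(X)\subset\mathrm{Fun}(X,\mathrm{Perf}(\mathcal O))$ be the thick subcategory generated by the local systems $q_*\mathcal O$, for finite covers $q\colon X'\to X$. It is an object of the ∞-category $\mathcal T$ of small, idempotent complete, stable, $\mathcal O$-linear symmetric monoidal ∞-categories. The endomorphism algebra of its unit is $\mathcal O^X$.

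**Theorem D.** *Let $X$ be a connected space with a connected finite cover that is nilpotent of finite type. For every space $Y$, the map*
$$\mathrm{Map}(Y,X)\to\mathrm{Map}_{\mathcal T}(\mathcal P(X),\mathcal P(Y))$$
*is an equivalence.*

This includes every connected finite complex with finite fundamental group. For example, it distinguishes the Poincaré sphere from $S^3$, which no functor inverting homology equivalences can do.

The ring $\mathcal O$ is not canonical: it is built by transfinite induction and has the cardinality $\mathfrak c$ of the continuum. Section 6 shows that no smaller ring works, and that finite type cannot be dropped from Theorem A for any ring.

**Sources of the methods.** The arithmetic square and the deformation argument in §3 follow [M2]. The spectrum $H(B)$ defined there is an $E_\infty$ analogue of the cohomology of Toën's Hilbert additive group [T]. The lifting arguments in §4 follow the pattern of [Y, Cor. 7.6.1] and [A, Thm. 6.1]. For the Tannakian viewpoint of §5, compare [W]. The main new ingredients are the criterion (R2) and the construction of a ring satisfying both (R1) and (R2).

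## 2. Construction of a Mandell ring

Put
$$W_p=W(\overline{\mathbb F}_p),\quad K_p=W_p[1/p],\quad W=\prod_pW_p,\quad \mathbb B=W\otimes\mathbb Q,\quad \mathbb A=\widehat{\mathbb Z}\otimes\mathbb Q .$$
The ring $\mathbb B$ is the restricted product of the fields $K_p$. An element of $\mathbb B$ lies in $\mathbb A$ exactly when its $p$-component lies in $\mathbb Q_p$ for every $p$.

Call a $\mathbb Q$-subalgebra $S\subset\mathbb B$ *transverse* if $S\cap\mathbb A=\mathbb Q$.

**Lemma 2.1.** *Let $S$ be transverse with $|S|<\mathfrak c$, and let $b\in\mathbb B\setminus(S+\mathbb A)$. There is $a\in\widehat{\mathbb Z}$ such that $f(b+a)\notin\mathbb A$ for every nonconstant $f\in S[T]$. In particular, $S[b+a]$ is transverse and is a polynomial ring over $S$.*

*Proof.* Let $f=c_nT^n+c_{n-1}T^{n-1}+\cdots$ with $n\ge1$ and $c_n\ne0$. Put
$$g(T)=f(b+T)=c_nT^n+(nc_nb+c_{n-1})T^{n-1}+\cdots\in\mathbb B[T].$$
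Suppose that $g\in\mathbb A[T]$. Then $c_n\in S\cap\mathbb A=\mathbb Q$, so $nc_n$ is a nonzero rational number. The second coefficient then gives $b\in S+\mathbb A$, a contradiction.

We may therefore choose a prime $p=p(f)$ such that the component $g_p\in K_p[T]$ does not lie in $\mathbb Q_p[T]$. By Lagrange interpolation, the set
$$E_f=\{t\in\mathbb Z_p: g_p(t)\in\mathbb Q_p\}$$
has at most $n$ elements.

For each prime $p$, the union of the sets $E_f$ with $p(f)=p$ has cardinality at most $|S|<\mathfrak c$. Choose $a_p\in\mathbb Z_p$ outside this union, and let $a=(a_p)_p$. For each nonconstant $f$, the $p(f)$-component of $f(b+a)$ then lies outside $\mathbb Q_{p(f)}$. ∎

**Proposition 2.2.** *There is a Mandell ring $\mathcal O\subset W$ such that $\mathcal O/p=\overline{\mathbb F}_p$ for all $p$, the ring $S=\mathcal O\otimes\mathbb Q$ is polynomial over $\mathbb Q$, and $\mathcal O=S\cap W$.*

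*Proof.* Enumerate $\mathbb B=\{b_\alpha\}_{\alpha<\mathfrak c}$. Start with $S_0=\mathbb Q$ and take unions at limit ordinals. If $b_\alpha\in S_\alpha+\mathbb A$, put $S_{\alpha+1}=S_\alpha$. Otherwise put $S_{\alpha+1}=S_\alpha[b_\alpha+a]$, with $a$ as in Lemma 2.1. The lemma applies because $|S_\alpha|\le\max(\aleph_0,|\alpha|)<\mathfrak c$.

The union $S$ is a polynomial ring over $\mathbb Q$ with
$$S\cap\mathbb A=\mathbb Q,\qquad S+\mathbb A=\mathbb B .$$
Put $\mathcal O=S\cap W$, so that $\mathcal O\otimes\mathbb Q=S$. Since $\mathbb A=\mathbb Q+\widehat{\mathbb Z}$, we have $\mathbb B=S+\widehat{\mathbb Z}$. Hence
$$\mathcal O+\widehat{\mathbb Z}=W,\qquad \mathcal O\cap\widehat{\mathbb Z}=\mathbb Q\cap\widehat{\mathbb Z}=\mathbb Z .$$
Thus $\mathcal O/\mathbb Z\cong W/\widehat{\mathbb Z}$. This group is complete because $W$ and $\widehat{\mathbb Z}$ are, so (R2) holds.

Since $S$ is a $\mathbb Q$-algebra, $\mathcal O\cap pW=p\mathcal O$. Since $\widehat{\mathbb Z}=\mathbb Z+p\widehat{\mathbb Z}$, we also have $W=\mathcal O+pW$. So $\mathcal O/p=W/p=\overline{\mathbb F}_p$, which gives (R1). ∎

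## 3. Discrete coefficients

For a space $X$ and an $E_\infty$-$\mathbb Z$-algebra $B$, put
$$X(B)=\mathrm{Map}_{\mathbb Z}(\mathbb Z^X,B).$$
This is covariant in both variables and preserves limits in $B$. Evaluation at points gives a natural map $\eta\colon X\to X(B)$.

**Lemma 3.1.** *If $X$ has finite type and $M\in D(\mathbb Z)$ has $\pi_iM=0$ for $i>b$, then $\mathbb Z^X\otimes_{\mathbb Z} M\simeq M^X$.*

*Proof.* The chains on $X$ split as $\bigoplus_nP_n[n]$, where $P_n=H_n(X)$ is a perfect complex. So $M^X=\prod_nP_n^\vee[-n]\otimes_{\mathbb Z} M$. The $n$th factor has no homotopy above degree $b-n$, so the product is also the sum. Apply this to both $M$ and $\mathbb Z$. ∎

Consequently, a commutative ring $R$ models a finite type space $X$ if and only if $\eta\colon X\to X(R)$ is an equivalence.

We use the following known results.

**(I1) Eilenberg–Moore.** Let $X=X_1\times_{X_0}X_2$, where all four spaces have finite type and $X_0$ is simply connected. Then $\mathbb Z^X\simeq\mathbb Z^{X_1}\otimes_{\mathbb Z^{X_0}}\mathbb Z^{X_2}$. (Lemma 3.1 reduces this to the classical statement over prime fields; see [L, §1.1].) Hence $X\mapsto X(B)$ preserves such pullbacks.

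**(I2) Cartan–Serre.** For $n\ge1$, the $E_\infty$-$\mathbb Q$-algebra $\mathbb Q^{K(\mathbb Z,n)}$ is free on the fundamental class. The ring $H^*(K(\mathbb Z,n);\mathbb F_p)$ is generated by Steenrod operations applied to the fundamental class.

**(I3) Mandell** ([M1, §6 and Appendix A]; see also [L, §2.2]). Let $F_n$ be the free $E_\infty$-$\mathbb F_p$-algebra on a class $x$ of cohomological degree $n\ge1$. The fundamental class exhibits $\mathbb F_p^{K(\mathbb Z/p,n)}$ as the pushout of
$$\mathbb F_p\longleftarrow F_n\xrightarrow{x\mapsto x-P^0x}F_n .$$
Here $P^0$ is a power operation of arity $p$. It commutes with suspension and is the $p$th power in degree $0$.

**(I4) Square-zero extensions** [HA, §7.4.1]. A square-zero extension $B'\to B$ by a module $M$ is a base change of the zero section $B\to B\oplus M[1]$. Surjections of ordinary rings with square-zero kernel are of this form. So are the maps in the Postnikov tower of a connective commutative algebra, in any presentably symmetric monoidal stable ∞-category with a compatible $t$-structure.

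**Lemma 3.2.** *Let $\theta$ be either $\eta\colon X\to X(B)$, or the transformation $X(B)\to X(B')$ induced by a map $B\to B'$. If $\theta$ is an equivalence for all $K(\mathbb Z,n)$ with $n\ge1$, then it is an equivalence for all connected nilpotent $X$ of finite type.*

*Proof.* The space $K(\mathbb Z/m,n)$ is the fibre of a self-map of $K(\mathbb Z,n+1)$. So (I1) shows that $\theta$ is an equivalence for $K(\pi,n)$ whenever $\pi$ is finitely generated abelian and $n\ge1$.

A principal refinement of the Postnikov tower writes $X=\lim X_s$, where $X_0=*$ and $X_{s+1}$ is the fibre of a map $X_s\to K(\pi_s,n_s+1)$. Here $\pi_s$ is finitely generated abelian, $n_s\ge1$, and $n_s\to\infty$. By (I1), $\theta$ is an equivalence for each $X_s$. Finally, $\mathbb Z^X=\operatorname{colim}\mathbb Z^{X_s}$, so $X(B)=\lim X_s(B)$, and likewise for $B'$. ∎

### The spectrum $H(B)$

Let $K$ be a finite pointed complex, and let $P=\mathbb Z[2]\otimes K$ be its reduced chain complex shifted by two. The dual of the counit $\mathbb Z\otimes\Sigma^\infty_+\Omega^\infty P\to P$ is a map $P^\vee\to\mathbb Z^{\Omega^\infty P}$. Restricting along it gives natural maps
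$$\Omega^\infty P\xrightarrow{\ \eta\ }(\Omega^\infty P)(B)\xrightarrow{\ \varepsilon\ }\Omega^\infty(P\otimes_{\mathbb Z}B).$$
Their composite is induced by the unit of $B$.

All three terms are reduced excisive functors of $K$, the middle one by (I1). Such functors are the same as spectra [HA, §1.4.2]. We define a spectrum $H(B)$ by
$$(\Omega^\infty P)(B)=\Omega^\infty(H(B)[2]\otimes K).$$
The functor $H$ preserves limits. There are natural maps $\mathbb Z\xrightarrow{\eta}H(B)\xrightarrow{\varepsilon}B$ whose composite is the unit. Taking $K$ to be a sphere or a Moore space, and looping, gives
$$K(\mathbb Z,n)(B)=\Omega^\infty(H(B)[n]),\qquad K(\mathbb Z/p,n)(B)=\Omega^\infty((H(B)/p)[n])\qquad(n\ge1).\tag{1}$$
For $n\ge3$, multiplication by $p$ on $K(\mathbb Z,n)$ comes from a self-map of $S^{n-2}$. It therefore induces multiplication by $p$ on $H(B)$.

**Lemma 3.3.** *Let $B$ be an $E_\infty$-$\mathbb F_p$-algebra. Then $H(B)$ is $p$-complete, and there are exact sequences, natural in $B$,*
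$$\pi_{i+1}B\xrightarrow{1-P^0}\pi_{i+1}B\to\pi_i(H(B)/p)\to\pi_iB\xrightarrow{1-P^0}\pi_iB .$$
*The composite $\mathbb F_p\xrightarrow{\eta}\pi_0(H(B)/p)\to\pi_0B$ is the unit.*

*Proof.* For $X$ of finite type, $X(B)=\mathrm{Map}_{\mathbb F_p}(\mathbb F_p^X,B)$. By (I2), multiplication by $p$ on $K(\mathbb Z,n)$ induces zero on reduced mod $p$ cohomology. The colimit of $\mathbb F_p^{K(\mathbb Z,n)}$ along this map is therefore $\mathbb F_p$. Mapping into $B$, for all $n\ge3$, shows that $\lim(\cdots\xrightarrow{p}H(B)\xrightarrow{p}H(B))=0$. So $H(B)$ is $p$-complete.

By (I3), there is a fibre sequence
$$K(\mathbb Z/p,n)(B)\to\Omega^\infty(B[n])\xrightarrow{1-P^0}\Omega^\infty(B[n]),$$
whose first map is evaluation on the fundamental class. Take homotopy groups with $n$ large and use (1). ∎

The vanishing in the next lemma is known [M2, §§3–4], [L, §2.4]. We include the short proof.

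**Lemma 3.4.** *Let $X$ be nilpotent of finite type.*

1. *The $E_\infty$ cotangent complex $L$ of $\mathbb Z^X$ over $\mathbb Z$ is rational.*
2. *If $M$ is a complete $B$-module, then $X(B)\to X(B\oplus M)$ is an equivalence. Hence $X(-)$ inverts square-zero extensions by complete modules.*
3. *For every commutative ring $R$, the map $X(R^\wedge_p)\to X(R/pR)$ is an equivalence.*

*Proof.* (1) We may assume that $X$ is connected. Let $B$ be an $E_\infty$-$\mathbb F_p$-algebra and $M$ any $B$-module. The operation $P^0$ vanishes on $\pi_*M\subset\pi_*(B\oplus M)$, since $M$ has zero multiplication. By Lemma 3.3, $H(B)\to H(B\oplus M)$ is a mod $p$ equivalence of $p$-complete spectra, hence an equivalence.

Lemma 3.2 now gives $X(B)\simeq X(B\oplus M)$. Taking $B=\mathbb F_p^X$ shows that all derivation spaces of $\mathbb F_p^X$ are contractible. Thus $L\otimes_{\mathbb Z}\mathbb F_p=L_{\mathbb F_p^X/\mathbb F_p}=0$ for all $p$.

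(2) Put $C=\mathbb Z^X$. The fibres of the projection $X(B\oplus M)\to X(B)$ are
$$\Omega^\infty\hom_C(L,M)=\Omega^\infty\hom_C(L\otimes\mathbb Q,M)=\Omega^\infty\hom_C(L,\hom(\mathbb Q,M))=*.$$

(3) We have $R^\wedge_p=\lim_m R\otimes_{\mathbb Z}\mathbb Z/p^m$. The transition maps are square-zero extensions by $R\otimes_{\mathbb Z}\mathbb F_p$. The map $R\otimes_{\mathbb Z}\mathbb F_p\to R/pR$ is a square-zero extension by a shift of the $p$-torsion subgroup $R[p]$. These modules are complete, so (2) applies. ∎

**Proposition 3.5.** *Let $R$ be a commutative ring.*

1. *The only possibly nonzero homotopy groups of $H(R)/p$ are $\pi_0$ and $\pi_{-1}$. They are the kernel and cokernel of $x\mapsto x-x^p$ on $R/pR$. On $\pi_0$, the map $\eta$ induces the unit map from $\mathbb F_p$.*
2. *The fibre $N(R)$ of $\varepsilon\colon H(R)\to R$ is complete.*
3. *$\pi_iH(R)=0$ unless $i\in\{-1,0\}$.*

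*Proof.* (1) Let $X=K(\mathbb Z/p,n)$. Since $\mathbb Z^X[1/p]=\mathbb Z[1/p]$, the space $X(B)$ is contractible when $p$ is invertible in $B$. The pullback $R=R[1/p]\times_{R^\wedge_p[1/p]}R^\wedge_p$ and Lemma 3.4(3) give
$$X(R)\simeq X(R_p^\wedge)\simeq X(R/pR).$$
So $H(R)/p\simeq H(R/pR)/p$, and Lemma 3.3 applies.

(2) The functor $N=\mathrm{fib}(\varepsilon)$ preserves limits. By (I2), it vanishes on $\mathbb Q$-algebras. The arithmetic square of $R$ therefore gives $N(R)\simeq\prod_pN(R_p^\wedge)$.

By Lemmas 3.4(3) and 3.3, the spectrum $H(R_p^\wedge)\simeq H(R/pR)$ is $p$-complete. Hence $N(R_p^\wedge)$ is $p$-complete, and the product is complete.

(3) By (1), $N(R)/p$ has homotopy only in degrees $-1$ and $0$. In any other degree, $\pi_i(N(R)^\wedge_p)$ is both $p$-divisible and derived $p$-complete, so it vanishes. By (2), $N(R)$ is concentrated in degrees $-1$ and $0$. The same then holds for $H(R)$. ∎

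**Proof of Theorem B(1) and Theorem A.** We first show that $R$ is a Mandell ring if and only if $\eta\colon\mathbb Z\to H(R)$ is an equivalence.

A map of spectra is an equivalence exactly when it is one modulo every prime and after applying $\hom(\mathbb Q,-)$. Indeed, the first condition makes its cofibre $C$ rational, and then $C=\hom(\mathbb Q,C)$.

By Proposition 3.5(1), the first condition for $\eta$ is (R1). By Proposition 3.5(2), the second says that $\hom(\mathbb Q,\mathbb Z)\to\hom(\mathbb Q,R)$ is an equivalence. Given (R1), this is (R2).

(a)⇒(b). By Lemma 3.2, $R$ models every connected nilpotent space of finite type. Cochains turn finite disjoint unions into products, so it remains to show that the nonzero ring $R$ has no nontrivial idempotents.

Let $e$ be an idempotent. By (R1), $e$ is $0$ or $1$ modulo each prime $p$. Thus $p$ is invertible in $eR$ or in $(1-e)R$. In either case, the class of $e$ in $R/\mathbb Z$ lies in the image of a $\mathbb Z[1/p]$-module, so it vanishes in the $p$-completion. By (R2), this class is zero. Hence $e\in\mathbb Z$, and $e\in\{0,1\}$.

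(b)⇒(c) is immediate.

(c)⇒(a). By formula (1), $\eta\colon\mathbb Z\to H(R)$ is an isomorphism on $\pi_i$ for $i\ge-1$. By Proposition 3.5(3), it is an equivalence.

Theorem A now follows from Proposition 2.2. ∎

## 4. Spherical and synthetic coefficients

Let $A$ be a connective commutative algebra in a category as in (I4), and let $m\geq 1$. The module $\pi_mA$ is restricted from $\pi_0A$. So (I4) gives a pullback square
$$\begin{array}{ccc}\tau_{\le m}A&\longrightarrow&\pi_0A\\ \downarrow&&\downarrow\\ \tau_{\le m-1}A&\longrightarrow&\pi_0A\oplus(\pi_mA)[m+1],\end{array}\tag{2}$$
whose right-hand map is the zero section. It is a square of $A$-algebras through its initial vertex.

**Proof of Theorem B(2).** Put $R=\pi_0A$. For a nilpotent finite complex $X$, let $T(B)=\mathrm{Map}_{\mathbb S}(\mathbb S^X,B)$. Finiteness gives $T(B)=\mathrm{Map}_B(B^X,B)$, and $T(B)=X(B)$ when $B$ is a $\mathbb Z$-algebra.

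Write $T_m=T(\tau_{\le m}A)$, so that $T(A)=\lim T_m$. By (2), the map $T_m\to T_{m-1}$ is a base change of
$$s_m\colon X(R)\to X(R\oplus(\pi_mA)[m+1]).$$

Assume (a). Each $s_m$ is an equivalence by Lemma 3.4(2). Thus $T(A)\simeq X(R)\simeq X$, which proves (b). Clearly (b) implies (c).

Assume (c), and take $X=S^1$. By Lemma 3.4(1) and (I2), the cotangent complex of $\mathbb Z^X$ is $\mathbb Z^X\otimes\mathbb Q[-1]$. So $s_m$ is a section of a map whose fibres are the connected spaces $\Omega^\infty(\hom(\mathbb Q,\pi_mA)[m+2])$. Every fibre $G_m$ of $T_m\to T_{m-1}$ is therefore connected, with
$$\pi_mG_m=\mathrm{Ext}(\mathbb Q,\pi_mA),\qquad\pi_{m+1}G_m=\mathrm{Hom}(\mathbb Q,\pi_mA),$$
and no other homotopy.

By Proposition 3.5(3), $T_0$ is $1$-truncated. Inductively, $T_{m-1}$ is $m$-truncated. Since $G_m$ is $(m-1)$-connected, all boundary maps vanish, and we obtain exact sequences
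$$1\to\pi_jG_m\to\pi_jT_m\to\pi_jT_{m-1}\to1 .$$
It follows that $\pi_jT(A)=\pi_jS^1$ surjects onto each $\pi_jT_m$. The rational vector spaces $\pi_jG_m$ thus embed in cyclic groups, so they vanish.

Hence $\pi_mA$ is complete for all $m\geq1$, and $S^1\simeq T(A)\simeq S^1(R)$. By Theorem B(1), $R$ is a Mandell ring. ∎

Now consider decreasingly filtered spectra with Day convolution. Define cochains and "models" in filtered $E_\infty$-rings by the same formulas as before.

**Theorem 4.1.** *Let $A$ be a filtered $E_\infty$-ring such that:*

1. *$\mathrm{gr}^iA=0$ for $i<0$, and $F^iA$ is $i$-connective for $i\ge0$;*
2. *$R=\mathrm{gr}^0A$ is a discrete Mandell ring, and each $\mathrm{gr}^iA$ is bounded above;*
3. *$\pi_mF^0A$ is complete for all $m\ge1$.*

*Then $A$ models every nilpotent space $X$ of finite type.*

*Proof.* Let $\iota$ be the symmetric monoidal left adjoint of $F^0$. Thus $F^i\iota M$ is $M$ for $i\le0$ and zero for $i>0$. Use the levelwise $t$-structure on filtered spectra. Then $A$ is connective and $\pi_0A=\iota R$.

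We claim that
$$A^X\otimes_A\iota R\longrightarrow(\iota R)^X=\iota(R^X)\tag{3}$$
is an equivalence on associated gradeds. The functor $\mathrm{gr}$ is symmetric monoidal and preserves limits and colimits. The graded ring $G=\mathrm{gr}\,A$ is an augmented algebra over its weight zero part $R$. Lemma 3.1, applied in each weight, gives $R^X\otimes_RG\simeq G^X$. Hence $G^X\otimes_GR\simeq R^X$, which proves the claim.

Put $\Psi(B)=\mathrm{Map}_A(A^X,B)$. Inverting graded equivalences is a symmetric monoidal localization, whose local objects are those with $\lim_iF^i=0$. So for an $\iota R$-algebra $B$ with $\lim_iF^iB=0$, the map (3) gives
$$\Psi(B)\simeq\mathrm{Map}_{\iota R}(\iota(R^X),B)\simeq X(F^0B).$$

This applies to both terms in the right column of (2), because $F^i\pi_mA=0$ for $i>m$. So $\Psi$ takes that column to $X(R)\to X(R\oplus(\pi_mF^0A)[m+1])$, which is an equivalence by Lemma 3.4(2). Therefore
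$$\Psi(A)=\lim_m\Psi(\tau_{\le m}A)\simeq X(R)\simeq X,$$
compatibly with the evaluation maps from $X$. ∎

**Proof of Theorem C.** The ring $\mathcal O$ is torsion free, and $\mathcal O/p$ is perfect for every $p$. For such a ring, Antieau glues spherical Witt vectors to obtain an $E_\infty$-ring $\mathbb S_{\mathcal O}$ with $\pi_*\mathbb S_{\mathcal O}=\mathcal O\otimes_{\mathbb Z}\pi_*\mathbb S$ [A, Prop. 7.3]. By Serre's finiteness theorem, each positive homotopy group has bounded exponent and so is complete. Theorem B(2) gives the first assertion.

The synthetic sphere is given by $F^i\mathbb S_{\mathrm{syn}}=\mathrm{Tot}(\tau_{\ge2i}MU^{\otimes\bullet+1})$; see [GIKR]. It has $F^i=\mathbb S$ for $i\le0$ and $\lim_iF^i=0$. Its graded pieces satisfy
$$\pi_{2i-s}\mathrm{gr}^i=\mathrm{Ext}^{s,2i}_{MU_*MU}(MU_*,MU_*).$$
The normalized cobar complex shows that this group vanishes unless $0\le s\le i$. So $\mathrm{gr}^0=\mathbb Z$, the spectrum $\mathrm{gr}^i$ has homotopy in degrees $[i,2i]$, and $F^i$ is $i$-connective.

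Tensoring with $\mathbb S_{\mathcal O}$ tensors all homotopy groups with $\mathcal O$. Hence Theorem 4.1 applies. ∎

## 5. Beyond nilpotent spaces

The additional input is that $\mathrm{Spec}\,\mathcal O$ is simply connected.

**Lemma 5.1.** *Every finite étale $\mathcal O$-algebra $D$ of rank $d$ is isomorphic to $\mathcal O^d$.*

*Proof.* The finite étale $S$-algebra $D\otimes\mathbb Q$ descends to a polynomial subring of $S$ in finitely many variables. Affine space over $\overline{\mathbb Q}$ is simply connected. Hence $D\otimes\mathbb Q\cong k\otimes_{\mathbb Q}S$ for a finite étale $\mathbb Q$-algebra $k$.

The ring $W_p$ is strictly henselian, so $D\otimes_{\mathcal O}W_p$ is split. Thus $k\otimes_{\mathbb Q}K_p$ is split, and $k$ is unramified at $p$. This holds for every $p$, so Minkowski's theorem gives $k=\mathbb Q^d$.

There are therefore $d$ distinct $\mathcal O$-algebra maps $D\to S$. Their images are integral over $\mathcal O$, so they lie in $S\cap W=\mathcal O$. A finite étale cover of degree $d$ of a connected scheme is split if it has $d$ distinct sections. ∎

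Put $\Phi(X)=\mathrm{Map}_{\mathcal T}(\mathcal P(X),\mathrm{Perf}(\mathcal O))$. Taking stalks gives a natural map $X\to\Phi(X)$.

**Lemma 5.2.** *Let $q\colon X'\to X$ be a Galois cover of connected spaces, of finite degree $d$. Every fibre of $\Phi(X')\to\Phi(X)$ is a set with $d$ elements, and $X'\simeq X\times_{\Phi(X)}\Phi(X')$.*

*Proof.* Put $E=q_*\mathcal O$. The adjunction $(q^*,q_*)$ restricts to $\mathcal P(X)$ and $\mathcal P(X')$, and satisfies the projection formula. Each object $V$ of $\mathcal P(X')$ is a retract of $q^*q_*V$. So on Ind-categories $q_*$ is conservative, and it also preserves colimits.

These three properties identify $\mathrm{Ind}\,\mathcal P(X')$ with the symmetric monoidal category of $E$-modules in $\mathrm{Ind}\,\mathcal P(X)$ [MNN, Prop. 5.29]. By the universal property of module categories [HA, §4.8.5], the fibre over $\omega\in\Phi(X)$ is $\mathrm{Map}_{\mathcal O}(D,\mathcal O)$, where $D=\omega(E)$.

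The algebra $D$ is a perfect complex. Since $q$ is Galois, $D\otimes_{\mathcal O} D\simeq D^{\times d}$ as $D$-algebras. For a residue field $\kappa$ of $\mathcal O$, the Poincaré Laurent polynomial $h_\kappa$ of $D\otimes_{\mathcal O}\kappa$ therefore satisfies $h_\kappa^2=dh_\kappa$. So $h_\kappa$ is the constant $0$ or $d$.

The unit followed by the transfer $\mathcal O\to E\to\mathcal O$ is multiplication by $d$. So $D$ is nonzero at the generic point. The Euler characteristic of a perfect complex is locally constant, hence $h_\kappa=d$ for every $\kappa$.

It follows that $D$ is a projective module of rank $d$ in degree zero. It is faithfully flat and splits after base change to itself, so it is finite étale. By Lemma 5.1, $D\cong\mathcal O^d$, and the fibre has $d$ elements.

If $\omega$ is the stalk at $x\in X$, then $D=\mathcal O^{q^{-1}(x)}$. The evaluation map $q^{-1}(x)\to\mathrm{Map}_{\mathcal O}(D,\mathcal O)$ is a bijection. This proves the last assertion. ∎

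**Proof of Theorem D.** The group $\pi_1X$ is finitely generated. So it has a descending sequence of normal subgroups of finite index that is cofinal among all subgroups of finite index. Let $X_j\to X$ be the corresponding tower of covers. We may assume that each $X_j$ covers the given nilpotent cover. Then each $X_j$ is nilpotent of finite type.

The thick subcategory of $\mathcal P(X_j)$ generated by the unit is $\mathrm{Perf}(\mathcal O^{X_j})$. Every finite cover of $X_j$ becomes trivial on some later $X_{j'}$. Therefore
$$\operatorname{colim}_j\mathrm{Perf}(\mathcal O^{X_j})\longrightarrow\operatorname{colim}_j\mathcal P(X_j)$$
is an equivalence in $\mathcal T$. Mapping into $\mathrm{Perf}(\mathcal O)$ gives
$$\lim_j\Phi(X_j)\simeq\lim_j\mathrm{Map}_{\mathcal O}(\mathcal O^{X_j},\mathcal O).$$
By Theorem A, the map $\lim X_j\to\lim\Phi(X_j)$ is thus an equivalence.

By Lemma 5.2, this map is the base change of $X\to\Phi(X)$ along $\lim\Phi(X_j)\to\Phi(X)$. The fibres of the latter map are inverse limits of nonempty finite sets, so they are nonempty. Hence $X\to\Phi(X)$ is an equivalence.

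For general $Y$, consider
$$\mathrm{Map}(Y,X)\to\mathrm{Map}_{\mathcal T}(\mathcal P(X),\mathcal P(Y))\to\mathrm{Map}_{\mathcal T}\big(\mathcal P(X),\mathrm{Fun}(Y,\mathrm{Perf}(\mathcal O))\big)=\mathrm{Map}(Y,\Phi(X)).$$
The composite is an equivalence, and the second map is an inclusion of components. So both maps are equivalences. ∎

## 6. Sharpness

**Proposition 6.1.** *Every Mandell ring $R$ has cardinality at least $\mathfrak c$.*

*Proof.* By (R2), $R/\mathbb Z$ is the product of its $p$-completions. By (R1), $R/pR\ne\mathbb F_p$, so each of these infinitely many factors is nonzero. ∎

**Proposition 6.2.** *There is no commutative ring $R$ for which $X\mapsto R^X$ is fully faithful on all nilpotent spaces.*

*Proof.* Such a ring would be a Mandell ring by Theorem B. By (R2), $\mathrm{Hom}(\mathbb Q,R)=0$, and $V=\mathrm{Ext}(\mathbb Q,R)\cong\mathrm{Ext}(\mathbb Q,\mathbb Z)$ is an infinite-dimensional rational vector space.

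Let $X=\Sigma K(\mathbb Q,1)$. The augmentation ideal $I$ of $R^{K(\mathbb Q,1)}$ is $V[-2]$, which is rational. So $I$ is represented by a nonunital commutative dg algebra over $R\otimes\mathbb Q$.

The augmentation ideal of $R^X$ is the loop object $\Omega I=\widetilde C^*(S^1;\mathbb Q)\otimes_{\mathbb Q}I$. Its multiplication is zero, since $\widetilde C^*(S^1;\mathbb Q)$ is $\mathbb Q[-1]$ with zero multiplication. Thus $R^X$ is the trivial square-zero extension $R\oplus V[-3]$.

Every $R$-linear endomorphism of $V=H^3(X;R)$ therefore comes from an algebra endomorphism of $R^X$. Self-maps of $X$ act on $V=\mathrm{Ext}(H_2X,R)$ by rational scalars. Fullness forces $\mathrm{End}_R(V)=\mathbb Q$.

Since $R$ is commutative, its elements act $R$-linearly on $V$, hence by rational scalars. Then every $\mathbb Q$-linear endomorphism of $V$ is $R$-linear. This contradicts $\dim_{\mathbb Q}V>1$. ∎
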